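\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage{thmtools}
\usepackage{thm-restate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{myclaim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newenvironment{proofof}[1]{\medskip\noindent\emph{Proof of #1. }\ignorespaces}{\hfill$\square$\par\medskip}
\newenvironment{proofclaim}{\noindent\emph{Proof. }\ignorespaces}{\hfill$\diamond$\par\medskip}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\tilde{\mathcal{O}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Diameter computation on directed graphs of bounded distance VC-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The distance VC-dimension of a graph is the VC-dimension of the family of its balls.
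Ducoffe, Habib and Viennot conjectured that a constant bound $d$ on this parameter suffices for computing the diameter in truly subquadratic time.
Chan et al.\ confirmed this for unweighted undirected graphs, with running time $\Ot(mn^{1-1/(2d)})$.
For directed graphs and for weighted graphs, the known algorithms for arbitrary diameter also need sublinear separators.
We study whether this extra assumption can be removed.
\begin{itemize}
\item Our main result is a Monte Carlo algorithm for the diameter and the radius of {\em every} unweighted {\em directed} graph of distance VC-dimension at most $d$, in time $\Ot(mn^{1-1/d})$.
It needs neither separators nor a bound on the diameter.
This running time was previously known for undirected graphs of polylogarithmic diameter.
\item We compute all the eccentricities of such a digraph in time $\Ot(mn^{1-1/(2d-1)})$.
For this, only the out-balls need to have VC-dimension at most $d$.
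\item With edge weights the situation is different.
A truly subquadratic algorithm for the radius of weighted undirected graphs of distance VC-dimension at most $9$ would refute the $k$-Cycle Hypothesis.
\end{itemize}
Our main tool is a procedure that turns approximations of the balls around a vertex into the exact balls, in time nearly proportional to the size of the errors.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper is about exact diameter computation in directed graphs.
With $n$ vertices and $m$ arcs, one breadth-first search per vertex solves the problem in time $\Oh(mn)$.
We call an algorithm {\em truly subquadratic} if it runs in time $\Oh(mn^{1-\varepsilon})$ for some $\varepsilon>0$.
On general sparse graphs, such an algorithm would give a truly subquadratic one for Orthogonal Vectors~\cite{RV13}, and so one looks for structural assumptions that help.

Ducoffe, Habib and Viennot~\cite{DHV} proposed to bound the {\em distance VC-dimension}, that is, the VC-dimension of the hypergraph of all balls.
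They showed that in a graph of distance VC-dimension $d$, one can test whether the diameter is at most $k$ in time $\Ot(k\cdot mn^{1-\varepsilon_d})$, where $\varepsilon_d=2^{-\Oh(d)}$.
In their main theorem they removed the factor $k$ for the monotone classes with strongly sublinear separators.
They conjectured that the separators are unnecessary, and they asked about weighted graphs.
We prove the conjecture for directed graphs, and we give evidence against its extension to weighted graphs.

\subsection{Related work}

\paragraph{Undirected graphs.}
Duraj, Konieczny and Pot\k{e}pa~\cite{DKP24} improved the parameterized bound of~\cite{DHV} to $\Ot(k\cdot mn^{1-1/d})$, and they suggested that this bound may be tight.
Chan, Chang, Gao, Kisfaludi-Bak, Le and Zheng~\cite{CCG25} then settled the conjecture for unweighted undirected graphs, with running time $\Ot(mn^{1-1/(2d)})$.
They state the same bound for all eccentricities, in terms of a generalized distance VC-dimension.
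Their algorithm cuts the graph into pieces of small diameter that can only be entered through few boundary vertices.

\paragraph{Directed and weighted graphs.}
Le and Wulff-Nilsen~\cite{LW24} proved that the directed balls of a $K_h$-minor free digraph have VC-dimension at most $h-1$.
They also gave a truly subquadratic diameter algorithm for these digraphs, which was improved by Karczmarz and Zheng~\cite{KZ25}.
Recently, Zheng~\cite{Zhe26} covered the real-weighted digraphs that have both constant distance VC-dimension and strongly sublinear separators; his bound for $K_h$-minor free digraphs is $\Ot(n^{2-1/(2h-2)})$.
All these algorithms rely on separators.
To our knowledge, no truly subquadratic algorithm was known for digraphs under the sole assumption of bounded distance VC-dimension.

\subsection{Our contributions}

We say that a digraph has {\em distance VC-dimension at most $d$} if its out-balls and its in-balls each form a hypergraph of VC-dimension at most $d$.
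For undirected graphs this is the usual notion.

\begin{restatable}{theorem}{mainThm}\label{thm:main}
For every fixed $d\geq 2$, there is a Monte Carlo algorithm that computes the diameter and the radius of any unweighted digraph of distance VC-dimension at most $d$ in time $\Ot(mn^{1-1/d})$.
Within the same time, for any given $R$, it computes the cardinalities of all the out-balls of radius $R$.
\end{restatable}

Thus, edge directions and a large diameter cost only polylogarithmic factors over the bound of~\cite{DKP24} for undirected graphs of constant diameter.
In the undirected case, Theorem~\ref{thm:main} also doubles the saving in the exponent of~\cite{CCG25}.
Our second result allows a different radius for every center, under a weaker hypothesis.

\begin{restatable}{theorem}{eccThm}\label{thm:ecc}
For every fixed $d\geq 2$, there is a Monte Carlo algorithm that computes all the eccentricities of any unweighted digraph whose out-balls have VC-dimension at most $d$ in time $\Ot(mn^{1-1/(2d-1)})$.
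\end{restatable}

Next we turn to weights.
The {\em $k$-Cycle Hypothesis}~\cite{AHR19,LVW18} states that for every $\varepsilon>0$ there is a $k$ such that no randomized algorithm detects a directed cycle of length $k$ in time $\Oh(m^{2-\varepsilon})$.
Under this hypothesis, the following result shows that Theorems~\ref{thm:main} and~\ref{thm:ecc} do not extend to weighted graphs, and that the separators in~\cite{Zhe26} cannot be dispensed with.

\begin{restatable}{theorem}{weightThm}\label{thm:weights}
Suppose that, for some $\varepsilon\in(0,1)$, the radius can be computed in time $\Oh(m^{2-\varepsilon})$ on undirected graphs with positive integer edge lengths in $\Oh(m)$ and distance VC-dimension at most $9$.
Then the $k$-Cycle Hypothesis is false.
\end{restatable}

\paragraph{Overview of our techniques.}
As in~\cite{DHV,DKP24}, we store a ball through its difference with a similar ball, and we recognize similar balls by their traces on a random sample.
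Growing all balls from radius $0$ would cost a factor equal to the diameter.
So, following~\cite{CCG25}, we only work in a short window of radii below the target $R$.
The difficulty is to get started inside the window.
In a digraph, deleting few vertices only makes the {\em strong components} small in diameter.
Between them remains an arbitrary acyclic structure, and so the cuts used in~\cite{CCG25} are not available.
We proceed as follows.
\begin{enumerate}
\item If the balls are known for a random half of the centers, then we can {\em forecast} the balls of the other centers with few errors.
Different radii may be forecast by different centers, and errors occur in both directions.
\item We {\em correct} a forecast, using exact distances to a sparse set of hubs that meets long shortest paths.
Simply propagating the forecast along the arcs would amplify its errors.
Instead we first erase its inconsistencies, by a randomized procedure that erases only polylogarithmically more than it has to.
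The hubs then restore exactness, at the price of a shorter window.
\item The distances to the hubs are read from the {\em in-balls} of the hubs, which are computed in the same way.
At every stage we double the number of centers and halve the window, so that each stage involves $\Ot(n)$ balls.
\end{enumerate}
Several ingredients come from earlier work.
Nested samples and persistent trees that list differences were used for the diameter in~\cite{DKP24}, building on~\cite{CW89,DHV}.
Random hubs go back to~\cite{UY91}, and their use at geometric scales to~\cite{Zwi02}.
We take a directed low-diameter decomposition from~\cite{BNW22}.
The sampling argument in Claim~\ref{claim:round} is in the spirit of least-element lists~\cite{Coh97} and of the peeling algorithm for vertex cover in~\cite{PR07}.

\subsection{Organization of the paper}

Sec.~\ref{sec:prelim} introduces our notation, the hubs and the data structures.
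Forecasts are constructed in Sec.~\ref{sec:forecast} and corrected in Sec.~\ref{sec:correct}, which is the technical core.
We prove Theorems~\ref{thm:main} and~\ref{thm:ecc} in Sec.~\ref{sec:algo}, and Theorem~\ref{thm:weights} in Sec.~\ref{sec:weights}.
Sec.~\ref{sec:open} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

Throughout, $d\geq 2$ is a known constant, and $\Ot$ hides polylogarithmic factors in $n$.
The guarantees of our randomized procedures hold with high probability (w.h.p.), that is, with probability $1-n^{-c}$ for a constant $c$ as large as we wish.
We only use polynomially many such guarantees.

\subsection{Digraphs and Diameter}

Except in Sec.~\ref{sec:weights}, $G=(V,E)$ is an unweighted, weakly connected digraph with $n\geq2$ vertices, so that $m\geq n-1$.
Distances may be infinite.
The {\em eccentricity} of $s$ is $\max_v\dist(s,v)$.
The diameter and the radius are the largest and the least eccentricity.
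For an integer $0\leq r<n$, the out-ball and the in-ball are
\[
B^+(s,r)=\{v\mid \dist(s,v)\leq r\},\qquad B^-(s,r)=\{v\mid \dist(v,s)\leq r\}.
\]
An {\em interval} is always an interval of integers.

We write $N[X]$ for the union of $X$ and its out-neighbours, and $N[v]$ for $N[\{v\}]$.
The {\em volume} of a vertex is $\vol(v)=1+\deg^+(v)+\deg^-(v)$, and $\vol(X)=\sum_{v\in X}\vol(v)$.
Note that $|N[X]|\leq\vol(X)$ and $\vol(V)=\Oh(m)$.
A {\em random half} of a set keeps each element independently with probability $1/2$.

\subsection{VC-dimension}

The {\em trace} of a hyperedge $B$ on a set $Y$ is $B\cap Y$.
The VC-dimension of a hypergraph is the largest cardinality of a set all of whose subsets are traces.
It does not increase when we delete vertices or hyperedges.

\begin{lemma}\label{lem:sample}
Consider a hypergraph on a set $X$, with at most $n^2$ hyperedges and VC-dimension at most $d$, and let $\mu$ be a positive weighting of $X$.
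Draw $y_1,\dots,y_k$ independently, with probabilities proportional to $\mu$, where $k\leq n^{\Oh(1)}$.
Set $Y_t=\{y_1,\dots,y_t\}$.
Then, for every $1\leq t\leq k$, there are $\Oh(t^d)$ traces on $Y_t$, and w.h.p.\ any two hyperedges $B,B'$ with the same trace on $Y_t$ satisfy $\mu(B\triangle B')=\Oh(\mu(X)\log n/t)$.
\end{lemma}

\begin{proof}
The first statement is the Sauer--Shelah lemma~\cite{Sau72,She72}.
A fixed set of weight more than $c\,\mu(X)\ln n/t$ misses $Y_t$ with probability at most $n^{-c}$.
The second statement follows by a union bound over $t$ and the pairs $B,B'$.
\end{proof}

The next lemma is essentially from~\cite{DKP24}. We include its short proof.

\begin{lemma}\label{lem:order}
Consider a list of at most $N\leq n$ subsets of an at most $N$-element set, of VC-dimension at most $d$, with membership tests in time $\Ot(1)$.
In time $\Ot(N^{1+1/d})$ we can order the list so that the symmetric differences of consecutive sets have total size $\Ot(N^{2-1/d})$.
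\end{lemma}

\begin{proof}
Let $k$ be the least power of two with $k\geq N^{1/d}$.
Apply Lemma~\ref{lem:sample} with uniform weights, and sort the sets lexicographically by their characteristic vectors on $y_1,\dots,y_k$.
Then only $\Oh(t^d)$ consecutive pairs differ on $Y_t$.
If $t$ is the least power of two for which a pair differs on $Y_t$, then its difference has size $\Oh(N\log n/t)$.
A pair that agrees on $Y_k$ has a difference of size $\Oh(N\log n/k)$.
The total is $\Ot(Nk^{d-1}+N^2/k)=\Ot(N^{2-1/d})$.
\end{proof}

\subsection{Hubs}

The {\em clusters} of a set $S\subseteq V$ are the strong components of $G-S$.
We call $S$ an {\em $h$-hub set} if:
\begin{itemize}
\item[(H1)] whenever $\dist(u,v)=h$, some shortest $uv$-path meets $S$;
\item[(H2)] $\dist(u,v)\leq h$ for all $u,v$ in a common cluster.
\end{itemize}
Both conditions are invariant under reversal of the arcs.
By (H1), if $h\leq\dist(u,v)<\infty$, then some shortest $uv$-path has a hub within distance $h$ from $u$, and some shortest $uv$-path has a hub within distance $h$ to $v$.

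\begin{lemma}[{\cite[Lemma 1.2]{BNW22}}]\label{lem:ldd}
Given a digraph with nonnegative integer arc lengths $\ell$ and a positive integer $D$, in time $\Ot(m+n)$ we can sample a set $E'$ of arcs with two properties.
Any two vertices that are strongly connected without $E'$ are at distance at most $D$ in the input digraph, in both directions.
Every arc $e$ is in $E'$ with probability $\Oh(\ell(e)\log^2n/D+n^{-10})$.
\end{lemma}

From now on, $L=\lfloor\log_2n\rfloor$ and $h_j=2^jh_0$, where $h_0=\Theta(\log^2n)$ is a large enough integer.

\begin{lemma}\label{lem:hubs}
In time $\Ot(m)$ we can construct sets $A_0=V,A_1,\dots,A_L$ such that every $A_j$ is an $h_j$-hub set of size $\Ot(n/2^j)$, and $A_{j+1}$ contains a random half of $A_j$ for $j<L$.
\end{lemma}

\begin{proof}
Replace every vertex $v$ by an arc $v^-v^+$ of length $1$, and every arc $uv$ by an arc $u^+v^-$ of length $0$.
For $1\leq j\leq L$, apply Lemma~\ref{lem:ldd} with $D=h_j$.
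Let $F_j$ be the set of all $v$ such that $E'$ has an arc entering $v^-$ or $v^+$.
Then $F_j$ satisfies (H2), and its expected size is $\Oh(n/2^j)$.
By keeping the smallest of $\Oh(\log n)$ trials, we get this size w.h.p.

Let $A_{j+1}$ be the union of $F_{j+1}$ and a random half of $A_j$.
Property (H2) is inherited by supersets.
Give every vertex an independent coin for every halving.
A vertex that wins its first $j$ coins is in $A_j$, so $A_j$ contains a random sample of rate $2^{-j}$.
This sample misses a fixed path of length $h_j$ with probability at most $e^{-h_0}$, which gives (H1).
Finally, set $F_0=V$.
Every vertex of $A_j$ is a vertex of some $F_i$, $i\leq j$, that survived $j-i$ halvings.
For each $i$ we expect $\Oh(n/2^j)$ such vertices, and we conclude by Chernoff bounds.
\end{proof}

\subsection{Representation of sets}

Give every vertex a random key of $\Theta(\log n)$ bits.
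The {\em fingerprint} of a set is the exclusive-or of its keys.
The {\em tree} of a set $X\subseteq V$ is a fixed balanced binary tree with leaf-set $V$, in which every node stores the cardinality and the fingerprint of the part of $X$ below it.
An insertion or a deletion copies one path, so it takes time $\Oh(\log n)$ and it preserves the old version~\cite{DSST89}.
Given the trees of $X$ and $X'$, we can list $X\triangle X'$ in time $\Ot(1+|X\triangle X'|)$, by descending wherever the fingerprints differ.
Until a first collision, the sets that we compare do not depend on the keys.
Hence w.h.p.\ there is no collision.

Once the sets $A_j$ are fixed, the {\em record} of $X$ consists of:
\begin{itemize}
\item[(R1)] the trees of $X$, of $N[X]$, and of $X\cap A_j$ for every $j$;
\item[(R2)] for every vertex $v$, the set of all $u\in X$ with $v\in N[u]$;
\item[(R3)] for every $j$ and every cluster $U$ of $A_j$, the set $X\cap U$ and the number of arcs from $X\setminus U$ to $U$; and for every $j$, the set of {\em unsupported} clusters, those for which $X\cap U$ is nonempty and this number is zero.
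\end{itemize}
Everything is kept in balanced search trees with path copying.
Thus, from the record of $X$ we get the record of $X\triangle\{v\}$ in time $\Ot(\vol(v))$, without destroying the former.
Consequently, {\em from the record of $X$ and the tree of $X'$, we get the record of $X'$ in time $\Ot(1+\vol(X\triangle X'))$.}
The records of $\emptyset$ and $V$ are built once, in time $\Ot(m)$.
Records of in-balls are taken in the reversed digraph.

\section{Computation of Forecasts with low Cost}\label{sec:forecast}

When the center $s$ is clear, we write $B_r$ for $B^+(s,r)$.

\begin{definition}
A {\em forecast} for $s$ on an interval $[a,b]$ of radii is a partition of $[a,b]$ into consecutive intervals $I_1,\dots,I_p$, called {\em pieces}.
Each piece comes with the records of two sets $P_i\subseteq Q_i$ and with an integer $K_i\geq1$, such that:
\begin{itemize}
\item[(F1)] $\dist(u,v)\geq|I_i|$ for all $u\in P_i$ and $v\notin Q_i$;
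\item[(F2)] the set $D_i=(Q_i\cup B_{\max I_i})\setminus(P_i\cap B_{\min I_i})$ has volume at most $K_i$.
\end{itemize}
The {\em cost} of the forecast is $\sum_iK_i$.
\end{definition}

The forecast predicts that $P_i\subseteq B_r\subseteq Q_i$ for all $r\in I_i$.
An error is paid for once per piece, however long the piece is.
This is what gives the exponent $1-1/d$.
The {\em trivial} forecast has one piece, with $P_1=\emptyset$, $Q_1=V$ and $K_1=\vol(V)$.

\begin{lemma}\label{lem:forecast}
Suppose that the out-balls have VC-dimension at most $d$.
Let $A\subseteq V$, let $J_s$ be a nonempty interval of radii for every $s\in A$, and set $T=\sum_{s\in A}|J_s|$.
Let $A'$ be a random half of $A$, and suppose that we have the record of $B^+(s,r)$ for all $s\in A'$ and $r\in J_s$.
Then in time $\Ot(mT^{1-1/d})$ we can compute, for every $s\in A$, a forecast on $J_s$, with total cost $\Ot(mT^{1-1/d})$.
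\end{lemma}

\begin{proof}
Let $k$ be the least power of two with $k\geq T^{1/d}$.
Apply Lemma~\ref{lem:sample} to the out-balls with $\mu=\vol$, and run a backward breadth-first search from each of $y_1,\dots,y_k$.
For $t\in\{1,2,4,\dots,k\}$, a {\em $t$-run} of $s$ is a maximal subinterval of $J_s$ on which the trace $B^+(s,r)\cap Y_t$ is constant.
Since the balls around $s$ are nested, $s$ has at most one $t$-run per trace, and at most $t+1$ such runs.
Every $2t$-run lies in a $t$-run.
We find all the runs, and the fingerprints of their traces, by sorting each $Y_t$ by distance from each $s$.

A $t$-run is {\em matched} if some $s'\in A'$ has a $t$-run with the same trace that is at least as long.
For a fixed trace, order its $t$-runs by nonincreasing length, independently of $A'$.
They belong to distinct centers, so w.h.p.\ only $\Oh(\log n)$ of them come before the first one with its center in $A'$.
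Hence there are $\Oh(t^d\log n)$ unmatched $t$-runs in total.

Let $I$ be a matched $t$-run of $s$, and let the matching run of $s'$ start at $\alpha$.
Set
\[
P=B^+(s',\alpha),\qquad Q=B^+(s',\alpha+|I|-1).
\]
We have the records of both sets, and (F1) holds by the triangle inequality.
The four balls $P$, $Q$, $B_{\min I}$ and $B_{\max I}$ have the same trace on $Y_t$.
The set in (F2) is covered by their pairwise differences.
So $I$ can serve as a piece of cost $\Oh(\lceil m\log n/t\rceil)$.

We now select the following intervals:
\begin{itemize}
\item every matched $k$-run;
\item for $t<k$, every matched $t$-run that contains an unmatched $2t$-run;
\item $J_s$ itself, with the trivial forecast, if $s$ has an unmatched $1$-run.
\end{itemize}
Every $r\in J_s$ is covered: consider the largest $t$, if any, for which the $t$-run containing $r$ is matched.
The selected intervals of $s$ form a laminar family.
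So its maximal members, taken once each, partition $J_s$, and these are our pieces.

At most $T$ intervals are selected by the first rule.
The second rule selects $\Ot(t^d)$ intervals for each $t$, and the third rule selects $\Ot(1)$.
Rounding up the costs adds at most the number of runs, which is $\Oh(nk)$.
So the total cost is
\[
\Ot\Big(\frac{Tm}{k}+\sum_{t}t^{d-1}m+nk\Big)=\Ot(mT^{1-1/d}).
\]
The running time is $\Ot(mk)$.
This is within the bound because $1/d\leq1-1/d$.
\end{proof}

\section{From Forecasts to exact Balls}\label{sec:correct}

This section is devoted to the following result, which does not involve the VC-dimension.

\begin{lemma}\label{lem:correct}
Let $S=A_j$ and $h=h_j$ for some $j$.
Let $s\in V$, and let $[a,b]$ be an interval of radii with $a=0$ or $b\geq a+4h$.
Suppose that we have a forecast of cost $K$ for $s$ on $[a,b]$, and the tree of $B_r\cap S$ for every $r\in[a,b]$.
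Then in time $\Ot(K+b-a)$ we can compute the record of $B_r$ for every $r\in[a+4h,b]$, and for every $r\in[a,b]$ if $a=0$.
\end{lemma}

\subsection{States and marks}

A {\em state} is a pair $(v,r)\in V\times[a,b]$, and $r$ is its {\em level}.
It is {\em true} if $v\in B_r$, and {\em false} otherwise.
A {\em step} goes from $(u,r)$ to $(v,r+1)$ whenever $v\in N[u]$.
We say that $(u,r)$ {\em leads to} $(v,r')$ if they are joined by a possibly empty sequence of steps, that is, if $\dist(u,v)\leq r'-r$.
A true state only leads to true states.

A {\em cell} is a set $\{v\}\times I_i$ of states, and its volume is $\vol(v)$.
Initially it is marked {\em in} if $v\in P_i$, it is marked {\em out} if $v\notin Q_i$, and it is {\em blank} otherwise.
States inherit the mark of their cell.
We will only modify marks by {\em erasing} them, which makes the cell blank.
We store the blank cells explicitly, piece by piece, and we read the other marks from the trees of $P_i$ and $Q_i$.

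The cell $\{v\}\times I_i$ is {\em faulty} if $v\in D_i$.
The faulty cells have total volume at most $K$, and they include the initially blank cells.
By the definition of $D_i$:
\begin{quote}
$(*)$ a cell that contains a true out-marked state or a false in-marked state is faulty.
\end{quote}

The vertices of $S\cup\{s\}$ are the {\em anchors}.
We know which states of the anchors are true.
We start by erasing the mark of every anchor cell that is as in $(*)$.
For the hubs, these cells are found in time $\Ot(K)$ by comparing the tree of $P_i\cap S$ with that of $B_{\min I_i}\cap S$, and the tree of $Q_i\cap S$ with that of $B_{\max I_i}\cap S$.
From now on, {\em all marks on anchor states are correct}.
At this point every blank cell is still faulty.

A {\em forward walk} is a sequence of steps that uses no in-marked state.
A {\em backward walk} follows steps in reverse and uses no out-marked state.
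In any cell, the states reached by forward walks from some given states form a final segment, so it is enough to find the earliest one.
We do so with Dijkstra's algorithm.
When the cell $\{v\}\times I_i$ is processed with earliest level $r$, we offer the states $(z,r+1)$ and $(z,\max I_i+1)$ for all $z\in N[v]$, and we discard the offers that are in-marked.
Up to a logarithmic factor, this {\em forward search} takes time proportional to the number of initial states plus the volume of the cells reached.
{\em Backward searches} are symmetric.
Both kinds can be confined to an interval of levels.

\subsection{Removal of conflicts}

A {\em conflict} is an in-marked state that leads to an out-marked state.
At least one of the two marks is wrong, but we cannot tell which.

\begin{lemma}\label{lem:conflict}
In time $\Ot(K)$ we can erase marks so that no conflict remains and the blank cells have total volume $\Ot(K)$.
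\end{lemma}

\begin{proof}
A {\em block} $\mathcal B$ is a set of consecutive pieces, and $K(\mathcal B)$ is the sum of their costs.
We arrange the pieces at the leaves of a balanced binary tree, of depth $\Oh(\log n)$, and we make the blocks of this tree conflict-free from the bottom up.
By (F1) there is no conflict within a piece, and erasing never creates one.
For some $\Lambda=\Theta(\log^5n)$ to be fixed at the end, we maintain that the blank cells of every block $\mathcal B$ have volume at most $\Lambda K(\mathcal B)$.

Consider a block $\mathcal B$ whose lower half and upper half are conflict-free.
Let $c=\max I_i$ be the last level of the lower half.
The {\em weight} of a cell is its volume if it is blank, and $\Lambda$ times its volume if it is marked.
Weights never increase.
A cell of $\mathcal B$ is {\em suspect} if it is faulty, or if it is blank when we start processing $\mathcal B$.
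The suspect cells have total weight at most
\[
W:=2\Lambda K(\mathcal B).
\]
A {\em crossing} is a step from $(u,c)$ to $(v,c+1)$ such that, when we start processing $\mathcal B$, the first state is not out-marked and the second one is not in-marked.

\begin{myclaim}\label{claim:list}
There are at most $W$ crossings, and we can list them in time $\Ot(W)$.
\end{myclaim}

\begin{proofclaim}
Every crossing has a blank end, or it goes from an in-marked state to an out-marked one.
In the latter case one of its ends is in a faulty cell, by $(*)$.
So every crossing has an end in a suspect cell, which gives the bound.

The crossings with a blank end are found by scanning the blank cells of $I_i$ and $I_{i+1}$.
The others have $u\in P_i$ and $v\notin Q_{i+1}$, and conversely every such step is a crossing.
Since $N[B_c]=B_{c+1}$, we have
\[
N[P_i]\triangle Q_{i+1}\subseteq N[P_i\triangle B_c]\cup(B_{c+1}\triangle Q_{i+1})\subseteq N[D_i]\cup D_{i+1}.
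\]
This set has at most $K_i+K_{i+1}$ vertices, and we list it using (R1).
For each $v\in N[P_i]\setminus Q_{i+1}$, we get the corresponding vertices $u$ from (R2).
\end{proofclaim}

Every crossing $e$ has two {\em cones}.
The cone $C^+(e)$ is the set of states of the upper half reached by forward walks from the second state of $e$.
The cone $C^-(e)$ is the set of states of the lower half reached by backward walks from the first state of $e$.
To {\em commit} a cone is to erase the marks of all the cells that it meets.
This only erases out-marks in the upper half and in-marks in the lower half.
So the cones do not change while we process $\mathcal B$.
A crossing is {\em settled} once one of its cones has been committed.

\begin{myclaim}\label{claim:settled}
If all the crossings are settled, then $\mathcal B$ is conflict-free.
\end{myclaim}

\begin{proofclaim}
A remaining conflict is a sequence of steps from an in-marked state $x$ of the lower half to an out-marked state $y$ of the upper half.
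Both halves were conflict-free at the start.
So at that time, no state of this sequence was out-marked in the lower half or in-marked in the upper half.
Hence the sequence contains a crossing $e$ with $x\in C^-(e)$ and $y\in C^+(e)$.
Settling $e$ erased the mark of $x$ or that of $y$, a contradiction.
\end{proofclaim}

Let $\Sigma$ be the union of the cones committed so far in $\mathcal B$.
The {\em residue} of a cone $C$ is the set of cells that meet $C\setminus\Sigma$.
The weight of the residue can only decrease with time.
In the upper half $\Sigma$ is closed under forward walks, and in the lower half it is closed under backward walks.
Therefore, a search that also discards the offers lying in $\Sigma$ visits exactly the residue.
To {\em try} a crossing with budget $\beta$, we run this search for each of its two cones, and we abort a search as soon as the weight of its cells would exceed $\beta$.
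We commit every cone whose search is completed.
Only its residue needs to be updated, so a try takes time $\Ot(1+\beta)$ and it erases marks of total volume at most $2\beta/\Lambda$.

We settle the crossings in rounds.
Let $\lambda=\Theta(\log^2n)$ be large enough.
Suppose that $q\geq 1$ crossings are unsettled at the start of a round, and call them {\em pending} throughout this round.
Let $g=\lceil\log_2q\rceil$.
\begin{itemize}
\item In phase $l=0,\dots,g-1$, we draw $2^l$ pending crossings uniformly and independently, and we try each of them with budget $\beta_l=\lambda W/2^l$.
\item In phase $g$, we try every pending crossing with budget $\beta_g=\lambda W/2^g$.
\end{itemize}

\begin{myclaim}\label{claim:round}
W.h.p., a round settles at least $q/2$ pending crossings.
\end{myclaim}

\begin{proofclaim}
The {\em right cone} of $e$ is $C^+(e)$ if the first state of $e$ is true, and $C^-(e)$ otherwise.
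The algorithm does not know which one it is.
In the first case the right cone consists of true states that are not in-marked.
In the second case it consists of false states that are not out-marked.
By $(*)$, right cones only meet suspect cells.

We construct sets $\Gamma_0\supseteq\dots\supseteq\Gamma_g$ of pending crossings such that, at the start of phase $l$, the right cone of every $e\in\Gamma_l$ has a residue of weight at most $\beta_l$.
As $\beta_0\geq W$, we can let $\Gamma_0$ contain all the pending crossings.

Let $l<g$.
Every member of $\Gamma_l$ that is drawn in phase $l$ has its right cone committed.
Fix a suspect cell.
The right cones that meet it do so in nested segments: final ones in the upper half, and initial ones in the lower half.
Order the corresponding members of $\Gamma_l$ by nonincreasing segment.
If one of them is drawn, then the cell is no longer in the residue of the right cone of any later one.
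The probability that none of the first $z$ is drawn is at most $e^{-z2^l/q}$.
So w.h.p., after the phase, every cell is in the residues of the right cones of only $\Oh(q\log n/2^l)$ members of $\Gamma_l$.

These residues therefore have total weight $\Oh(Wq\log n/2^l)$.
The number of those that are heavier than $\beta_{l+1}=\lambda W/2^{l+1}$ is $\Oh(q\log n/\lambda)$.
Since $g=\Oh(\log n)$, this is at most $q/(2g)$ for our choice of $\lambda$.
We remove the corresponding crossings from $\Gamma_l$ to obtain $\Gamma_{l+1}$.
In the end $|\Gamma_g|\geq q/2$, and phase $g$ settles all of $\Gamma_g$.
\end{proofclaim}

Hence $\Oh(\log n)$ rounds settle all the crossings.
In every phase the budgets sum to at most $\lambda W$, and there are $\Oh(\log^2n)$ phases in all.
So processing $\mathcal B$ takes time $\Ot(W)=\Ot(K(\mathcal B))$.
It erases marks of total volume
\[
\Oh(\lambda W\log^2n/\Lambda)=\Oh(K(\mathcal B)\log^4n),
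\]
where the constant does not depend on $\Lambda$.

Initially the blank volume of a block $\mathcal B$ is at most $K(\mathcal B)$.
The costs of its sub-blocks at any given depth sum to at most $K(\mathcal B)$.
So after $\mathcal B$ is processed, its blank volume is $\Oh(K(\mathcal B)\log^5n)$.
Choosing $\Lambda$ accordingly maintains the invariant.
Summing over the tree, the total time is $\Ot(K)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:correct}}

Assume first that $a>0$, and set $r_0=a+h$.
We apply Lemma~\ref{lem:conflict}, and then we proceed in four steps.
Each step only explores cells that are blank or faulty, and these have total volume $\Ot(K)$.

\paragraph{Step 1: making the out-marks correct.}
In every blank anchor cell, we find the earliest true state, if any, by binary search.
We run a forward search from all these states, and we erase the out-marks that it reaches.
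It only reaches true states that are not in-marked, so by $(*)$ it takes time $\Ot(K)$.

\begin{myclaim}\label{claim:out}
After Step 1, every out-marked state of level at least $r_0$ is false.
\end{myclaim}

\begin{proofclaim}
Suppose that $(v,r)$ is true and out-marked, with $r\geq r_0$.
Some shortest $sv$-path contains an anchor $x$ with $\dist(x,v)\leq h$: either $s$ itself, or a hub given by (H1).
Then $(x,r-\dist(x,v))$ has level at least $a$, it is true, and it leads to $(v,r)$.
There is no conflict, so the corresponding sequence of steps has no in-marked state.
Its first state is not out-marked either, because the marks on anchors are correct.
So this first state was blank, and the search has erased the mark of $(v,r)$, a contradiction.
\end{proofclaim}

\paragraph{Step 2: an initial set.}
Call a state of level at least $r_0$ {\em forbidden} if it is out-marked or if it is a false anchor state.
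By Claim~\ref{claim:out}, all forbidden states are false.
Let $Z$ be the set of all vertices $u$ such that $(u,r_0)$ leads to no forbidden state.
It has the following properties.
\begin{itemize}
\item[(Z1)] $B_{r_0}\subseteq Z$, and every anchor in $Z$ belongs to $B_{r_0}$.
\item[(Z2)] For $u\in Z$, the state $(u,r_0)$ leads to no out-marked state.
\item[(Z3)] If $u\in Z$ and $h\leq\dist(u,v)<\infty$, then $\dist(s,v)\leq r_0+\dist(u,v)$.
\end{itemize}
The first two are immediate.
For (Z3), take a hub $x$ on a shortest $uv$-path with $\dist(u,x)\leq h$.
Since $r_0+h\leq b$, the pair $(x,r_0+\dist(u,x))$ is a state, and $(u,r_0)$ leads to it.
So it is true, and (Z3) follows by adding $\dist(x,v)$.

To compute $Z$, call {\em seed} a state of level at least $r_0$ that is not out-marked, and that either is a false anchor state or has a step to an out-marked state.
Seeds are blank, since the marks on anchors are correct and there is no conflict.
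We find the latest seed of every blank cell by scanning its arcs and, for an anchor, by binary search.
Then we run a backward search from these seeds, confined to the levels at least $r_0$.
A vertex $u$ is in $Z$ if and only if $(u,r_0)$ is neither out-marked nor reached by this search.
The search only reaches false states that are not out-marked, so by $(*)$ it takes time $\Ot(K)$.
Let $I_i$ be the piece containing $r_0$.
The set $Z$ differs from $P_i$ only on blank or reached cells, so we get its record in time $\Ot(K)$.

\paragraph{Step 3: pruning.}
As long as some cluster $U$ of $S$ with $s\notin U$ is unsupported for $Z$, we delete $Z\cap U$ from $Z$.
Such clusters are provided by (R3).
No vertex of $B_{r_0}$ is deleted, because a shortest path from $s$ to it lies in $B_{r_0}\subseteq Z$ and would have an arc entering $U$.
So (Z1)--(Z3) are preserved.
For a deleted vertex $u$, the state $(u,r_0)$ is false and not out-marked.
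Hence this step takes time $\Ot(K)$.

\begin{myclaim}\label{claim:prune}
After Step 3, $Z\subseteq B_{r_0+2h}$.
\end{myclaim}

\begin{proofclaim}
Let $v_0\in Z$.
We define $v_1,v_2,\ldots\in Z$ as follows, and we stop at the first anchor.
If $v_l$ is not an anchor, let $U$ be its cluster.
If $s\in U$, we set $v_{l+1}=s$.
Otherwise $v_{l+1}$ is the tail of an arc from $Z\setminus U$ to $U$.
By (H2), $\dist(v_{l+1},v_l)\leq h+1$.
The clusters are the strong components of $G-S$, so none is visited twice by a non-anchor, and the sequence ends.
By (Z1) it ends in $B_{r_0}$.

If its last vertex is at distance less than $h$ to $v_0$, we are done.
Otherwise let $l$ be the least index with $\dist(v_l,v_0)\geq h$.
Then $\dist(v_l,v_0)\leq(h+1)+(h-1)=2h$, and (Z3) gives $\dist(s,v_0)\leq r_0+2h$.
\end{proofclaim}

\paragraph{Step 4: growing.}
Set $Z_{r_0}=Z$, and $Z_{r+1}=N[Z_r]$ for $r_0\leq r<b$.
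By (Z1) we have $B_r\subseteq Z_r$.
Conversely, let $r\geq r_0+3h=a+4h$ and $v\in Z_r$.
Then $\dist(u,v)\leq r-r_0$ for some $u\in Z$.
If $\dist(u,v)\geq h$, then $v\in B_r$ by (Z3).
Otherwise $\dist(s,v)\leq r_0+3h\leq r$ by Claim~\ref{claim:prune}.
So $Z_r=B_r$ for all $r\in[a+4h,b]$.

It remains to compute the records of the sets $Z_r$.
Let $E_i$ be the set of all $v$ whose cell $\{v\}\times I_i$ is blank or faulty, so that $\sum_i\vol(E_i)=\Ot(K)$.
For $r\in I_i$ with $r\geq r_0$, we have $P_i\setminus Z_r\subseteq P_i\setminus B_r\subseteq E_i$.
By (Z2) we also have $Z_r\setminus P_i\subseteq E_i$.
Now, for $r>r_0$, the tree of $Z_r$ is part of the record of $Z_{r-1}$.
If $r=\min I_i$, we derive the record of $Z_r$ from that of $P_i$, in time $\Ot(1+\vol(E_i))$.
Otherwise we derive it from that of $Z_{r-1}$.
In the latter case we only insert vertices of $E_i$, each at most once per piece.
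The total time is $\Ot(K+b-a)$.

\medskip
Finally, if $a=0$, we only perform Step 4, with $r_0=0$ and $Z=\{s\}$.
The record of $Z$ is derived from that of $P_1$.
Here $Z_r=B_r$ for all $r$, and $Z_r\triangle P_i\subseteq D_i$ for $r\in I_i$, so the same time bound applies.
\hfill$\square$

\section{Diameter computation in truly Subquadratic time}\label{sec:algo}

Suppose that every center $s$ has a target radius $0\leq r_s<n$.
Its {\em window} of width $w$ is $J_s(w)=[\max\{0,r_s-w\},r_s]$.
The two previous sections combine as follows.

\begin{lemma}\label{lem:extend}
Suppose that the out-balls have VC-dimension at most $d$.
Let $S=A_j$ and $w\geq4h_j$.
Let $A\subseteq V$, and let $A'$ be a random half of $A$.
Suppose that we have:
\begin{itemize}
\item the record of $B^+(s,r)$, for all $s\in A'$ and $r\in J_s(w)$;
\item the tree of $B^+(s,r)\cap S$, for all $s\in A$ and $r\in J_s(w)$.
\end{itemize}
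Then in time $\Ot(m(|A|w)^{1-1/d})$ we can compute the record of $B^+(s,r)$ for all $s\in A$ and $r\in J_s(w-4h_j)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:forecast} to the windows $J_s(w)$, and then Lemma~\ref{lem:correct} to each forecast.
Every window starts at $0$ or at $r_s-w$, so the latter lemma applies and it covers $J_s(w-4h_j)$.
With $T=\sum_s|J_s(w)|=\Oh(|A|w)$, the time is $\Ot(mT^{1-1/d}+T)$.
Since $T\leq n^2$ and $d\geq2$, we have $T\leq nT^{1-1/d}$.
\end{proof}

The set $S$ may depend on $A'$, because Lemma~\ref{lem:forecast} does not involve $S$.

\subsection{Application to all eccentricities}

We begin with the simpler algorithm, in which the distances to the hubs are computed directly.

\eccThm*

\begin{proof}
It suffices to compute $|B^+(s,r_s)|$ for all $s$, given arbitrary target radii $r_s$.
Indeed, the eccentricity of $s$ is the least $r$ with $|B^+(s,r)|=n$, and it is infinite if $r=n-1$ fails.
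So we can perform $n$ binary searches simultaneously, with fresh randomness in each of the $\Oh(\log n)$ calls.

Let $j$ be such that $2^j\leq n^{1/(2d-1)}<2^{j+1}$.
Set $S=A_j$ and $w_i=4h_j\cdot i$.
We run a backward breadth-first search from every hub.
For each $s$, we insert the hubs by increasing distance from $s$, and so we get the trees of $B^+(s,r)\cap S$ for all $r\in J_s(w_L)$.
This takes total time $\Ot(mn/2^j+n2^j)$.

Let $V_0=V$, and let $V_{i+1}$ be a fresh random half of $V_i$.
Then $|V_L|=\Ot(1)$.
For each $s\in V_L$ we get the records of all its out-balls in time $\Ot(m)$, by inserting the vertices in breadth-first order.
For $i=L-1,\dots,0$, we apply Lemma~\ref{lem:extend} with $A=V_i$, $A'=V_{i+1}$ and $w=w_{i+1}$.
It gives the records for all $s\in V_i$ and $r\in J_s(w_i)$, in time $\Ot(m(n2^j)^{1-1/d})$.
In the end we have the record of every $B^+(s,r_s)$.

By the choice of $j$, each of $n/2^j$, $2^j$ and $(n2^j)^{1-1/d}$ is in $\Oh(n^{1-1/(2d-1)})$.
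\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

When all the target radii are equal, the distances to the hubs are encoded in the in-balls of the hubs.
The next lemma extracts them without decompression.

\begin{lemma}\label{lem:transpose}
Let $G$ have distance VC-dimension at most $d$, let $A,S\subseteq V$ have size at most $N\leq n$, and let $r$ be a radius.
From the trees of $B^-(x,r)\cap A$ for all $x\in S$, we can compute the trees of $B^+(s,r)\cap S$ for all $s\in A$ in time $\Ot(N^{2-1/d})$.
\end{lemma}

\begin{proof}
We have $x\in B^+(s,r)$ if and only if $s\in B^-(x,r)$.
So the given trees provide membership tests for both families, and we can apply Lemma~\ref{lem:order} to each of them.
This orders $S$ as $x_1,x_2,\dots$ and $A$ as $s_1,s_2,\dots$, in time $\Ot(N^{1+1/d})\leq\Ot(N^{2-1/d})$.

Set $X_0=\emptyset$ and $X_l=B^-(x_l,r)\cap A$.
By listing all the differences $X_{l-1}\triangle X_l$, we get for every $s\in A$ the sorted list $\tau(s)$ of the indices $l$ with $s\in X_{l-1}\triangle X_l$.
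These lists have total length $\Ot(N^{2-1/d})$.
Moreover, $x_l\in B^+(s,r)$ if and only if $\tau(s)$ has an odd number of entries that are at most $l$.

We build the tree for $s_1$ directly.
By merging $\tau(s_i)$ and $\tau(s_{i+1})$, we list $(B^+(s_i,r)\triangle B^+(s_{i+1},r))\cap S$, in time linear in the two lists and the output.
We then derive the tree for $s_{i+1}$ from the tree for $s_i$.
Every list is merged at most twice, and the outputs have total size $\Ot(N^{2-1/d})$.
\end{proof}

\mainThm*

\begin{proof}
The first statement follows from the second one, by binary search on $R<n$.
Indeed, the diameter is at most $R$ if and only if all the out-balls of radius $R$ have cardinality $n$.
The radius is at most $R$ if and only if one of them does.

So fix $R<n$, and apply Lemma~\ref{lem:hubs} with fresh randomness.
Let $J_j=[\max\{0,R-8h_j\},R]$.
For $j=L,L-1,\dots,0$, we compute
\begin{center}
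the records of $B^+(s,r)$ and of $B^-(s,r)$, for all $s\in A_j$ and $r\in J_j$.
\end{center}
Since $A_0=V$, the last stage gives the result.
For $j=L$ there are $\Ot(1)$ centers, and breadth-first searches do it in time $\Ot(m)$.

Let $j<L$.
We describe the computation of the out-balls.
For the in-balls we reverse all the arcs, which preserves our hypotheses.
By (R1), stage $j+1$ provides the trees of $B^-(x,r)\cap A_j$, for all $x\in A_{j+1}$ and $r\in J_{j+1}$.
We apply Lemma~\ref{lem:transpose} to $A=A_j$ and $S=A_{j+1}$, for each of the $\Ot(2^j)$ radii in $J_{j+1}$.
This gives the trees of $B^+(s,r)\cap A_{j+1}$ for all $s\in A_j$ and $r\in J_{j+1}$, in time
\[
\Ot\big(2^j(n/2^j)^{2-1/d}\big)\leq\Ot(n^{2-1/d}).
\]

Next, $A_{j+1}$ contains a random half $A'$ of $A_j$, and stage $j+1$ provides the records of its out-balls with radii in $J_{j+1}$.
So we can apply Lemma~\ref{lem:extend} with $A=A_j$, $S=A_{j+1}$, $r_s=R$ and $w=8h_{j+1}$.
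As $8h_{j+1}-4h_{j+1}=8h_j$, it returns the records required at stage $j$.
Since $|A_j|\,w=\Ot(n)$, it takes time $\Ot(mn^{1-1/d})$.
There are $\Oh(\log n)$ stages, and the theorem follows.
\end{proof}

\section{Weighted graphs}\label{sec:weights}

Edge lengths allow us to hide an arbitrary graph inside a metric that is almost a circle.
A digraph is {\em layered} if its vertices are partitioned into a sequence of at least two layers, and every arc goes from one layer to the next.

\begin{lemma}\label{lem:circle}
Let $H$ be a layered digraph with $M$ vertices and arcs in total, with first layer $a_1,\dots,a_p$ and last layer $b_1,\dots,b_p$.
In time $\Oh(M)$ we can construct two undirected graphs $G_1$ and $G_2$, of size $\Oh(M)$, with positive integer lengths in $\Oh(M)$ and distance VC-dimension at most $9$, such that:
\begin{itemize}
\item the diameter of $G_1$ determines whether $a_i$ reaches $b_i$ for {\em every} $i$;
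\item the radius of $G_2$ determines whether $a_i$ reaches $b_i$ for {\em some} $i$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $T\geq p$ be the number of vertices outside the last layer.
We may assume that $T\geq2$.
Give the vertices of $H$ the {\em positions} $0,\dots,T+p-1$, layer by layer, with $a_i$ at $i-1$ and $b_i$ at $T+i-1$.
The graph $G_1$ consists of:
\begin{itemize}
\item a cycle $c_0c_1\dots c_{2T-1}$ with edges of length $10$, where $c_x$ has position $x$;
\item a {\em spoke} of length $1$ from every vertex of $H$ to the cycle vertex with the same position;
\item an edge of length $10(y-x)$ for every arc of $H$ from position $x$ to position $y$.
\end{itemize}
To obtain $G_2$, we attach a leaf to every $b_i$ by an edge of length $2$.
We also attach a leaf to every $c_x$ with $x\notin[T,T+p-1]$, by an edge of length $3$.
A leaf has the position of its neighbour.

Let $\delta(u,v)$ be ten times the cyclic distance, modulo $2T$, between the positions of $u$ and $v$.
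A $uv$-path has length at least $\delta(u,v)$ plus the lengths of the spokes and leaf edges that it uses.
Every vertex is within distance $3$ of the cycle vertex with the same position.
So in both graphs
\begin{equation}\label{eq:circle}
\delta(u,v)\leq\dist(u,v)\leq\delta(u,v)+6.
\end{equation}
An $a_ib_i$-path that uses a spoke uses two of them, so it has length at least $10T+2$.
One that stays in $H$ has length $10T$ if it follows the directions of the arcs, and at least $10T+20$ otherwise.
Hence $\dist(a_i,b_i)=10T$ if $a_i$ reaches $b_i$, and $\dist(a_i,b_i)=10T+2$ otherwise.
By~\eqref{eq:circle}, two vertices whose positions are not antipodal are at distance less than $10T$.

In $G_1$, the only antipodal pairs of vertices of $H$ are the pairs $a_i,b_i$.
All the other antipodal pairs are at distance at most $10T+1$.
So the diameter is at most $10T+1$ if and only if every $a_i$ reaches $b_i$.

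In $G_2$, every vertex outside $\{a_1,\dots,a_p\}$ is at distance at least $10T+3$ from the antipodal leaf.
The eccentricity of $a_i$ is $\dist(a_i,b_i)+2$.
So the radius is at most $10T+2$ if and only if some $a_i$ reaches $b_i$.

Finally, by~\eqref{eq:circle}, a ball with center $z$ that contains $v$ also contains every $u$ with $\delta(z,u)<\delta(z,v)$.
Let $v_1,v_2,v_3,v_4$ have distinct positions, in this cyclic order.
For every $z$, one of $\delta(z,v_2)$ and $\delta(z,v_4)$ is less than $\max\{\delta(z,v_1),\delta(z,v_3)\}$.
So no ball has trace $\{v_1,v_3\}$ on these four vertices.
A shattered set thus occupies at most three positions, and each position holds at most three vertices.
\end{proof}

\weightThm*

\begin{proof}
We use colour-coding~\cite{AYZ95}.
Given a digraph and a constant $k$, colour its vertices at random by $\mathbb Z_k$, and keep only the arcs that increase the colour by one.
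Split every vertex of colour $0$ into a source $a_i$ and a sink $b_i$.
In the resulting layered digraph, an $a_ib_i$-path corresponds to a $k$-cycle, and a given $k$-cycle survives with probability at least $k^{-k}$.
By Lemma~\ref{lem:circle}, a constant number of radius computations detects a $k$-cycle with probability at least $2/3$.
This takes time $\Oh(m^{2-\varepsilon})$, with the same $\varepsilon$ for every $k$.
\end{proof}

\section{Open problems}\label{sec:open}

For all the eccentricities of a digraph, we fall short of the bound $\Ot(mn^{1-1/d})$.
The proof of Theorem~\ref{thm:main} needs a common target radius in order to exchange the roles of centers and hubs.
We do not know whether the loss in Theorem~\ref{thm:ecc} is necessary, and we prove no lower bound for unweighted graphs.
It would also be interesting to derandomize our algorithms.

For the weighted diameter, Lemma~\ref{lem:circle} gives a reduction from the problem of verifying reachability for a list of given pairs.
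We have not shown that this problem is hard under the $k$-Cycle Hypothesis, so Theorem~\ref{thm:weights} only concerns the radius and the eccentricities.
Finally, our construction exploits the fact that balls do not see small differences between distances.
Does the generalized distance VC-dimension of~\cite{CCG25,KZ25} allow a truly subquadratic algorithm for weighted graphs without separators?

\begin{thebibliography}{99}

\bibitem{AYZ95} N.~Alon, R.~Yuster and U.~Zwick. Color-coding. {\em J. ACM} 42, 1995.

\bibitem{AHR19} B.~Ancona, M.~Henzinger, L.~Roditty, V.~Vassilevska Williams and N.~Wein. Algorithms and hardness for diameter in dynamic graphs. {\em ICALP}, 2019.

\bibitem{BNW22} A.~Bernstein, D.~Nanongkai and C.~Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. {\em FOCS}, 2022. arXiv:2203.03456.

\bibitem{CCG25} T.~M.~Chan, H.-C.~Chang, J.~Gao, S.~Kisfaludi-Bak, H.~Le and D.~W.~Zheng. Truly subquadratic time algorithms for diameter and related problems in graphs of bounded VC-dimension. {\em FOCS}, 2025. arXiv:2510.16346.

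\bibitem{CW89} B.~Chazelle and E.~Welzl. Quasi-optimal range searching in spaces of finite VC-dimension. {\em Discrete Comput. Geom.} 4, 1989.

\bibitem{Coh97} E.~Cohen. Size-estimation framework with applications to transitive closure and reachability. {\em J. Comput. Syst. Sci.} 55, 1997.

\bibitem{DSST89} J.~R.~Driscoll, N.~Sarnak, D.~D.~Sleator and R.~E.~Tarjan. Making data structures persistent. {\em J. Comput. Syst. Sci.} 38, 1989.

\bibitem{DHV} G.~Ducoffe, M.~Habib and L.~Viennot. Diameter computation on $H$-minor free graphs and graphs of bounded (distance) VC-dimension. {\em SODA}, 2020. arXiv:1907.04385.

\bibitem{DKP24} L.~Duraj, F.~Konieczny and K.~Pot\k{e}pa. Better diameter algorithms for bounded VC-dimension graphs and geometric intersection graphs. {\em ESA}, 2024. arXiv:2307.08162.

\bibitem{KZ25} A.~Karczmarz and D.~W.~Zheng. Subquadratic algorithms in minor-free digraphs: (weighted) distance oracles, decremental reachability, and more. {\em SODA}, 2025. arXiv:2410.12003.

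\bibitem{LW24} H.~Le and C.~Wulff-Nilsen. VC set systems in minor-free (di)graphs and applications. {\em SODA}, 2024. arXiv:2304.01790.

\bibitem{LVW18} A.~Lincoln, V.~Vassilevska Williams and R.~Williams. Tight hardness for shortest cycles and paths in sparse graphs. {\em SODA}, 2018.

\bibitem{PR07} M.~Parnas and D.~Ron. Approximating the minimum vertex cover in sublinear time and a connection to distributed algorithms. {\em Theoret. Comput. Sci.} 381, 2007.

\bibitem{RV13} L.~Roditty and V.~Vassilevska Williams. Fast approximation algorithms for the diameter and radius of sparse graphs. {\em STOC}, 2013.

\bibitem{Sau72} N.~Sauer. On the density of families of sets. {\em J. Combin. Theory Ser. A} 13, 1972.

\bibitem{She72} S.~Shelah. A combinatorial problem; stability and order for models and theories in infinitary languages. {\em Pacific J. Math.} 41, 1972.

\bibitem{UY91} J.~D.~Ullman and M.~Yannakakis. High-probability parallel transitive-closure algorithms. {\em SIAM J. Comput.} 20, 1991.

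\bibitem{Zhe26} D.~W.~Zheng. Real-weighted diameter and eccentricities of minor-free and bounded VC-dimension graphs in truly subquadratic time. {\em ESA}, LIPIcs 388, article 61, 2026.

\bibitem{Zwi02} U.~Zwick. All pairs shortest paths using bridging sets and rectangular matrix multiplication. {\em J. ACM} 49, 2002.

\end{thebibliography}

\end{document}
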